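\documentclass[a4paper,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\tr}{tr}
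\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Jac}{Jac}
\numberwithin{equation}{section}

\title{The twisted Ruelle zeta function at zero characterizes constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed oriented surface of genus $G$ with Anosov geodesic flow. For hyperbolic metrics, Frahm and Spilioti showed that the Ruelle zeta function twisted by any finite-dimensional complex representation $\chi$ of $\pi_1(\Sigma)$ vanishes at $s=0$ to order $(2G-2)\dim\chi$. We prove that this property characterizes constant curvature. For every other Anosov metric there are irreducible representations for which the order is $(2G-2)\dim\chi+1$, and others for which it is $(2G-2)\dim\chi-1$. In particular, this proves the first part of a conjecture of Humbert and Tao.
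\end{abstract}

\noindent{\small\textbf{Mathematics Subject Classification (2020)} --- Primary: 37C30; Secondary: 11M36, 37D40, 53C24.}

\section{Introduction}

The Ruelle zeta function of a surface is an Euler product over its prime closed geodesics, and it can be twisted by any representation of the fundamental group. Its order at the origin is known to be a topological quantity in three situations: when the metric is hyperbolic, when the representation is unitary, and when the representation is generic. The purpose of this paper is to determine the metrics for which this remains true for \emph{all} representations. They turn out to be exactly the metrics of constant curvature.

Let $(\Sigma,g)$ be an \emph{Anosov surface}, that is, a smooth closed connected oriented Riemannian surface whose geodesic flow is Anosov. Every metric of negative curvature is an example. Let $G\geq2$ be the genus and $\Gamma=\pi_1(\Sigma)$. For a finite-dimensional complex representation $\chi$ of $\Gamma$ and $\RE(s)\gg0$, put
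\[
R(s;\chi):=\prod_{[\gamma]\ \mathrm{prime}}\det\big(\Id-\chi(\gamma)e^{-sl(\gamma)}\big),
\]
where $l(\gamma)$ is the length of the closed geodesic in the primitive conjugacy class $[\gamma]$. This function extends meromorphically to $\C$ (see \cite{GLP,DZ16} and, for the twisted version, \cite{DGRS,HT}). We write $m(\chi)$ for its order at $s=0$.

A \emph{tower} is a sequence $\Gamma_1\supset\Gamma_2\supset\cdots$ of normal subgroups of $\Gamma$, of finite index $d_n$, with trivial intersection. Towers exist because $\Gamma$ is residually finite. Our main result is the following.

\begin{thmalph}[see Theorem~\ref{thm:main}]\label{thm:A}
Let $(\Sigma,g)$ be an Anosov surface whose curvature is not constant, and let $(\Gamma_n)$ be a tower. For all sufficiently large $n$, every neighbourhood in $\Hom(\Gamma,\GL_{d_n}(\C))$ of the regular representation of $\Gamma/\Gamma_n$ contains irreducible representations $\chi_+$ and $\chi_-$ with
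\[
m(\chi_\pm)=(2G-2)\dim\chi_\pm\pm1.
\]
\end{thmalph}

Together with the theorem of Frahm and Spilioti \cite{FS}, this shows that both their formula for the order and their functional equation are equivalent to constant curvature.

\begin{coralph}[see Corollary~\ref{cor:equiv}]\label{cor:B}
For an Anosov surface $(\Sigma,g)$ the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $g$ has constant curvature;
\item $m(\chi)=(2G-2)\dim\chi$ for every $\chi$;
\item $m(\chi)\geq(2G-2)\dim\chi$ for every irreducible $\chi$;
\item $m(\chi)\leq(2G-2)\dim\chi$ for every irreducible $\chi$;
\item there is a meromorphic function $\Phi$ with $R(s;\chi)R(-s;\chi)=\Phi(s)^{\dim\chi}$ for every $\chi$.
\end{enumerate}
If they fail, then $m(\chi)-(2G-2)\dim\chi$ takes every integer value.
\end{coralph}

The exceptional representations come from an exact description of the divisor for characters close to the trivial one. Let $\cH(\Sigma)$ be the space of real harmonic one-forms, with its $L^2$ inner product $(\cdot,\cdot)$ and Hodge star $*$. The covariance of the winding of geodesics defines a positive operator $S$ on $\cH(\Sigma)$, see Subsection~\ref{sec:cov}. We extend these objects complex linearly to $\cH_\C(\Sigma)=\cH(\Sigma)\otimes\C$, and set $\chi_\omega(\gamma)=\exp\int_\gamma\omega$ for $\omega\in\cH_\C(\Sigma)$. Let $A$ be the area of $g$ and $A_0=4\pi(G-1)$.

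\begin{thmalph}[see Theorem~\ref{thm:local}]\label{thm:C}
Let $(\Sigma,g)$ be an Anosov surface. For small $\omega\in\cH_\C(\Sigma)$, the function $R(s;\chi_\omega)$ has the same divisor in a fixed disc around $s=0$ as
\[
s^{2G-2}\,\frac{s-\nu(\omega)}{s-\lambda(\omega)},
\]
where $\lambda$ and $\nu$ are holomorphic and
\begin{equation}\label{eq:taylor}
\lambda(\omega)=\frac{(S\omega,\omega)}{A}+O(|\omega|^3),\qquad
\nu(\omega)=-\frac{(S^{-1}{*\omega},*\omega)}{A_0}+O(|\omega|^3).
\end{equation}
\end{thmalph}

\paragraph{Relation to previous results.}
Fried \cite{Fried} proved the formula $m(\chi)=(2G-2)\dim\chi$ for hyperbolic metrics and unitary $\chi$. Frahm and Spilioti \cite[Corollaries B and C]{FS} removed the unitarity assumption and obtained the functional equation $R(s;\chi)R(-s;\chi)=(2\sin\pi s)^{2(2G-2)\dim\chi}$. Their work was extended to hyperbolic orbisurfaces in \cite{BFS}. In variable curvature, the formula for the order is due to Dyatlov and Zworski \cite{DZ17} for the trivial representation, and to Ceki\'c and Paternain \cite[Corollary 1.9]{CP} for unitary ones.

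The closest result is that of Humbert and Tao \cite[Theorem 1]{HT}. For each Anosov metric, they prove the formula for all irreducible representations outside a set of complex codimension at least one. They knew of no case in which it fails, and conjectured that it fails for some negatively curved metric and some representation \cite[Conjecture 1(1)]{HT}. Theorem~\ref{thm:A} shows that it fails, in both directions, for every Anosov metric of non-constant curvature. We do not address the second part of their conjecture, which concerns acyclic representations of the fundamental group of the unit tangent bundle.

For three-manifolds, the order at zero of the untwisted zeta function changes under perturbations of a hyperbolic metric \cite{CDDP}. Becker and Lawton \cite{BL} combined this with characters tending to the trivial one to give counterexamples to Fried's conjecture. Like them, we follow the cluster of resonances at zero as the character varies, but here the metric is fixed and need not be close to a hyperbolic one. The expansion of $\lambda$ in \eqref{eq:taylor} is classical, see for instance \cite{KS}. The new information in Theorem~\ref{thm:C} concerns $\nu$.

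\paragraph{Outline of the proof.}
The two quadratic forms in \eqref{eq:taylor} are proportional exactly when $(*S)^2$ is a scalar. If they are not proportional, the hypersurfaces $\{\lambda=0\}$ and $\{\nu=0\}$ differ, and the order at zero jumps along each of them. By induction of representations, it is enough to find this behaviour on a finite covering. So we must prove that the operators $S_n$ of the coverings in a tower do not have $(*S_n)^2$ scalar.

Write $g=\varrho^2g_0$ with $g_0$ hyperbolic. We establish two asymptotic trace formulas:
\begin{equation}\label{eq:traces}
\lim_{n\to\infty}\frac{\tr\big((*S_n)^2\big)}{d_n}=-\frac1{2\pi}\int_\Sigma\varrho^2\,dA_0,\qquad
\lim_{n\to\infty}\frac{\tr S_n}{d_n}\leq\frac1{2\pi}\int_\Sigma\varrho\,dA_0 .
\end{equation}
If $(*S_n)^2$ is scalar for infinitely many $n$, they force equality in the Cauchy--Schwarz inequality for $\varrho$. This last step follows the idea of Katok's entropy rigidity theorem \cite{Katok}. The proof of \eqref{eq:traces} uses Kazhdan's theorem on Bergman kernels, and a resolvent estimate which holds uniformly on all finite coverings without any assumption on their spectral gap.

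\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} recalls what we need about Anosov surfaces and resonances, and introduces $S$. Section~\ref{sec:tower} contains the uniform estimate and the trace formulas. In Section~\ref{sec:zeta} we study the zeta function near the origin and prove the results stated above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Anosov surfaces}

Let $\pi\colon M=S\Sigma\to\Sigma$ be the unit tangent bundle, $\varphi_t$ the geodesic flow and $X$ its generator. Let $\partial_\theta$ generate the rotations of the fibres. Both vector fields preserve the Liouville measure $d\mu=dA\,d\theta$, which has mass $2\pi A$. The flip $\cF(x,v)=(x,-v)$ preserves $\mu$ and reverses the flow.

Let $\alpha$ be the Liouville form and $\psi$ the connection form. Then $\psi(X)=0$, $\psi(\partial_\theta)=1$ and $d\psi=-K\,dA$, where $K$ is the curvature. Here and below, forms on $\Sigma$ are identified with their pull-backs to $M$. We orient $M$ by $\alpha\wedge d\alpha=-dA\wedge\psi$, the volume form of $\mu$. A one-form $\eta$ on $\Sigma$ defines the function $\hat\eta=\iota_X\eta$, that is, $\hat\eta(x,v)=\eta_x(v)$. It is odd under $\cF$ and satisfies $\partial_\theta\hat\eta=-\widehat{*\eta}$. We write
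\[
[\eta,\eta']:=\int\eta\wedge\eta'=(*\eta,\eta').
\]

Let $TM=\R X\oplus E_s\oplus E_u$ be the Anosov splitting, with $\|d\varphi_t|_{E_s}\|+\|d\varphi_{-t}|_{E_u}\|\leq Ce^{-\kappa t}$ for $t\geq0$. Let $\tS$ be the universal covering of $\Sigma$. We use three standard facts.
\begin{enumerate}[({A}1)]
\item The line bundles $E_s$ and $E_u$ lie in $\ker\alpha$, are orientable and are nowhere vertical \cite{Kl}. They are of class $C^{1+\beta}$ for some $\beta\in(0,1)$ \cite{HK}. We fix a unit vector field $U$ spanning $E_s$.
\item There are no conjugate points \cite{Kl}. In polar coordinates around any point of $\tS$ the metric is $dt^2+J(t,v)^2d\theta^2$, and (A1) gives $J(t,v)\geq ce^{\kappa t}$ for $t\geq1$.
\item The orbits of $U$ in $S\tS$ meet a given compact set in sets of uniformly bounded length. Indeed, they lie over level curves of Busemann functions. These functions have unit gradient and uniformly bounded Hessian, so the bound follows from the divergence theorem.
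\end{enumerate}

\subsection{Resonances at zero}

Let $\Omega^k_0$ be the bundle of $k$-forms on $M$ annihilated by $\iota_X$. Denote by $\cD'_s$ and $\cD'_u$ the distributional sections whose wave front set lies in the annihilator of $\R X\oplus E_s$ and of $\R X\oplus E_u$, respectively. An element of $\cD'_s$ can be multiplied by an element of $\cD'_u$, and the Leibniz rule holds. For $\omega\in\cH_\C(\Sigma)$ put
\[
d_\omega=d+\omega\wedge{},\qquad L_\omega=d_\omega\iota_X+\iota_Xd_\omega=\cL_X+\hat\omega .
\]
We quote the following results. Some of the references use the opposite direction of time, which amounts to conjugating by $\cF$.
\begin{enumerate}[({R}1)]
\item The resolvent $(s-L_\omega)^{-1}$ on $\Omega_0^k$ extends meromorphically from $\RE(s)\gg0$ to $\C$. For bounded $s$ and $\omega$, it is the resolvent of an operator with discrete spectrum on a fixed anisotropic Sobolev space, on which multiplication by smooth functions is bounded. Its Laurent coefficients preserve $\cD'_s$, and the eigenvectors are exactly the eigendistributions in $\cD'_s$. See \cite{FSj,DZ16} and \cite[Section 2.3]{DZ17}.
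\item The order of $R(\cdot\,;\chi_\omega)$ at $s$ is $m_1-m_0-m_2$, where $m_k$ is the algebraic multiplicity of $s$ as an eigenvalue on $\Omega^k_0$. See \cite{DZ16,DGRS} and \cite[(1.4)]{HT}. Multiplication by $d\alpha$ shows that $m_2=m_0$.
\item For $\omega=0$ the eigenvalue $0$ is semisimple, with $m_0=1$ and $m_1=2G$ \cite[Proposition 3.1 and Lemma 2.4]{DZ17}.
\end{enumerate}
By (R3) we can write $(s-\cL_X)^{-1}=s^{-1}\Pi+R_0+O(s)$, where $\Pi$ is the spectral projector and $\cL_XR_0=R_0\cL_X=\Pi-\Id$. On functions, $\Pi$ is the mean value. On $\Omega^1_0$ we use the pairing
\[
\pair{u}{u^*}=\int_M\alpha\wedge u\wedge u^*\qquad(u\in\cD'_s,\ u^*\in\cD'_u).
\]
The transpose of $\cL_X$ is $-\cL_X=\cF^*\cL_X\cF^*$, so the transpose of $\Pi$ is $\cF^*\Pi\cF^*$. Hence the pairing between the range of $\Pi$ and its image under $\cF^*$ is non-degenerate.

\subsection{The covariance operator}\label{sec:cov}

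For a harmonic form $\omega$ and $s>0$ let
\[
f_{\omega,s}=(s-X)^{-1}\hat\omega=\int_0^\infty e^{-st}\,\hat\omega\circ\varphi_t\,dt .
\]
Since $\hat\omega$ has mean zero, $f_{\omega,s}$ converges as $s\downarrow0$ to the distribution $f_\omega=R_0\hat\omega\in\cD'_s$, and $Xf_\omega=-\hat\omega$. Define $S\colon\cH(\Sigma)\to\cH(\Sigma)$ by the Green--Kubo formula
\begin{equation}\label{eq:defS}
(S\omega,\eta)=\frac1{2\pi}\int_Mf_\omega\,\hat\eta\,d\mu .
\end{equation}
As in \cite{DZ17}, the forms $u_\eta=\eta+df_\eta$ are closed and annihilated by $\iota_X$, so they lie in the range of $\Pi$. The map $\eta\mapsto u_\eta$ is injective because $\pi^*$ is injective on $H^1$. By (R3) it identifies $\cH_\C(\Sigma)$ with the range of $\Pi$ on $\Omega_0^1$. Put $f_\eta^*=\cF^*f_\eta$ and $u^*_\eta=\cF^*u_\eta=\eta+df^*_\eta$. Then
\begin{equation}\label{eq:fstar}
\int_Mf^*_\eta\,\hat\omega\,d\mu=-2\pi(S\eta,\omega).
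\end{equation}

\begin{lem}\label{lem:S}
The operator $S$ is symmetric and positive definite, and
\[
\pair{u_\eta}{u^*_{\eta'}}=2\pi(S\eta,\eta').
\]
\end{lem}

\begin{proof}
Applying $\cF$ shows that $\int(\hat\omega\circ\varphi_t)\hat\eta\,d\mu$ is symmetric in $\omega$ and $\eta$. For real $\omega$ we have $\int f_{\omega,s}\hat\omega\,d\mu=s\|f_{\omega,s}\|^2_{L^2}\geq0$. Thus $S$ is symmetric and non-negative.

For every one-form $\xi$ on $M$ we have $d\alpha\wedge\xi=(\iota_X\xi)\,\alpha\wedge d\alpha$. In particular $d\alpha\wedge u^*_{\eta'}=0$, and Stokes' theorem gives $\int\alpha\wedge df_\eta\wedge u^*_{\eta'}=0$. Moreover $\alpha\wedge\eta\wedge\eta'=0$, since all three factors vanish on $\partial_\theta$. Hence
\[
\pair{u_\eta}{u^*_{\eta'}}=\int_M\alpha\wedge\eta\wedge df^*_{\eta'}=-\int_Mf^*_{\eta'}\,\hat\eta\,d\mu=2\pi(S\eta,\eta').
\]
This pairing is non-degenerate, so $S$ is invertible.
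\end{proof}

We shall also need a local representative of $*S\omega$. Define a distributional one-form $B\omega$ on $\Sigma$ by
\begin{equation}\label{eq:defB}
(B\omega,\eta)=\frac1{2\pi}\int_Mf_\omega\,\partial_\theta\hat\eta\,d\mu\qquad(\eta\text{ any smooth one-form}).
\end{equation}

\begin{lem}\label{lem:B}
The form $B\omega$ is closed and cohomologous to $*S\omega$.
\end{lem}

\begin{proof}
If $\eta=*dh$, then $\partial_\theta\hat\eta=X\pi^*h$, so $2\pi(B\omega,\eta)=\int\hat\omega\,\pi^*h\,d\mu=0$. If $\eta$ is harmonic, then $(B\omega,\eta)=-(S\omega,*\eta)=(*S\omega,\eta)$.
\end{proof}

\section{Harmonic analysis on a tower of coverings}\label{sec:tower}

Each finite covering $Y$ of $\Sigma$ is again an Anosov surface, and we use the notation of Section~\ref{sec:prelim} on it. All forms and functions in this section are real.

\subsection{A uniform estimate}

We define the Sobolev norms on $Y$ and $SY$ by lifting a fixed finite atlas and partition of unity. The constants in local elliptic estimates and in interpolation inequalities are then independent of $Y$. So is the norm of multiplication by the lift of a $C^{1+\beta}$ function on $H^{1+a}$, for $0<a<\beta$.

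The estimate below combines the contraction of $E_s$ and $E_u$ with the positivity of the symmetrized resolvent. The latter also plays a central role in Guillarmou's work \cite{Gui}.

\begin{prop}\label{prop:uniform}
Let $0<a<\beta$. There is a constant $C$ such that for every finite covering $Y$, every $\omega\in\cH(Y)$ and every $s>0$, the function $f=f_{\omega,s}$ satisfies
\begin{equation}\label{eq:unif1}
\|Uf\|_{L^2}+\|df\|_{H^{-1-a}}\leq C\|\omega\|_{L^2}.
\end{equation}
Moreover $f=\pi^*\bar f+r$, with $\bar f\in C^\infty(Y)$ and
\begin{equation}\label{eq:unif2}
\|d\bar f\|_{L^2}+\|r\|_{H^{-a}}+\|Ur\|_{L^2}\leq C\|\omega\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
We have $|U(\hat\omega\circ\varphi_t)|\leq Ce^{-\kappa t}|d\hat\omega|\circ\varphi_t$. Hence $f$ is continuously differentiable along $U$, and $\|Uf\|_{L^2}\leq C\|\omega\|_{H^1}\leq C\|\omega\|_{L^2}$.

For $F,F'\in L^2(SY)$ put
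\[
\mathcal C(F,F')=\int_0^\infty e^{-st}\int_{SY}(F\circ\varphi_t)F'\,d\mu\,dt,\qquad
\mathcal Q(F,F')=\mathcal C(F,F')+\mathcal C(F',F).
\]
The symmetric form $\mathcal Q$ is non-negative, since $\mathcal Q(F,F)=2s\|(s-X)^{-1}F\|^2_{L^2}$.

Let $Z$ be a smooth vector field on $SY$ and decompose it as $Z=Z_0+Z_s+Z_u$ along the Anosov splitting. By (A1), each component has $H^{1+a}$ norm at most $C\|Z\|_{H^{1+a}}$. For $t\geq0$, the integral $\int(F\circ\varphi_t)\dv Z_s\,d\mu$ is bounded by $C\|F\|_{L^2}\|Z_s\|_{H^1}$. After an integration by parts, it is also bounded by $Ce^{-\kappa t}\|F\|_{H^1}\|Z_s\|_{H^1}$. Interpolation in $F$ gives the bound $Ce^{-a\kappa t}\|F\|_{H^a}\|Z_s\|_{H^1}$. The same argument applies to $Z_u$ with time reversed. Therefore
\begin{equation}\label{eq:su}
|\mathcal C(F,\dv Z_s)|+|\mathcal C(\dv Z_u,F)|\leq C\|F\|_{H^a}\|Z\|_{H^{1+a}} .
\end{equation}
Next, $\dv Z_0=X(\alpha(Z))$, and $X(s-X)^{-1}$ has norm at most $2$ on $L^2$. So
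\begin{equation}\label{eq:zero}
|\mathcal C(F,\dv Z_0)|+|\mathcal C(\dv Z_0,F)|\leq C\|F\|_{L^2}\|Z\|_{L^2}.
\end{equation}
Taking $F=\dv Z_\bullet$ in these two estimates gives $\mathcal Q(\dv Z_\bullet,\dv Z_\bullet)\leq C\|Z\|^2_{H^{1+a}}$ for each of the three components. By the triangle inequality for $\mathcal Q$, the same holds for $Z$ itself.

Now $\hat\omega$ is the divergence of the vertical field $-(\partial_\theta\hat\omega)\partial_\theta$, whose $H^{1+a}$ norm is at most $C\|\omega\|_{L^2}$. The Cauchy--Schwarz inequality for $\mathcal Q$ and \eqref{eq:su} give
\[
|\mathcal C(\hat\omega,\dv Z_u)|\leq|\mathcal Q(\hat\omega,\dv Z_u)|+|\mathcal C(\dv Z_u,\hat\omega)|\leq C\|\omega\|_{L^2}\|Z\|_{H^{1+a}} .
\]
The terms $\mathcal C(\hat\omega,\dv Z_s)$ and $\mathcal C(\hat\omega,\dv Z_0)$ are bounded directly by \eqref{eq:su} and \eqref{eq:zero}. Since $\mathcal C(\hat\omega,\dv Z)=\int f\dv Z\,d\mu$, this proves \eqref{eq:unif1}.

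Finally, cover $\Sigma$ by finitely many small discs, and lift them together with a subordinate partition of unity to discs $D_i$ and functions $\phi_i$ on $Y$. Let $c_i$ be the average of $f$ against the weight $\pi^*\phi_i$, and set $\bar f=\sum_ic_i\phi_i$. The Poincar\'e inequality bounds the $H^{-a}$ norm of $f-c_i$ over $D_i$ by the $H^{-1-a}$ norm of $df$ over a slightly larger disc. It bounds $|c_i-c_j|$ for overlapping discs in the same way. Summing the squares gives $\|d\bar f\|_{L^2}+\|r\|_{H^{-a}}\leq C\|df\|_{H^{-1-a}}$. Since $Ur=Uf-U\pi^*\bar f$, we obtain \eqref{eq:unif2}.
\end{proof}

\subsection{Passage to the universal covering}

Fix a tower $(\Gamma_n)$. Let $Y_n=\Gamma_n\backslash\tS$, let $G_n=1+d_n(G-1)$ be its genus, and put $\cH_n=\cH(Y_n)$. Every compact subset of $\tS$ embeds in $Y_n$ for large $n$.

Let $\cH$ be the Hilbert space of $L^2$ harmonic one-forms on $\tS$, and $P$ the orthogonal projection onto it. A closed $L^2$ form $\xi$ differs from $P\xi$ by an $L^2$ limit of differentials of compactly supported functions. Hence
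\begin{equation}\label{eq:cup}
[\xi,\xi']=[P\xi,P\xi']\qquad\text{for closed $L^2$ forms }\xi,\xi'.
\end{equation}

For one-forms $\xi_n$ on $Y_n$, we write $\xi_n\rightharpoonup\xi$ if the norms $\|\xi_n\|_{L^2(Y_n)}$ are bounded and the lifts converge weakly to $\xi$ on compact subsets of $\tS$. Then $\|\xi\|_{L^2(\tS)}\leq\liminf\|\xi_n\|_{L^2(Y_n)}$, and every bounded sequence has such a convergent subsequence. If $\xi_n\in\cH_n$, then $\xi\in\cH$ and the convergence is locally smooth. We call the convergence \emph{strong} if also $\|\xi_n\|\to\|\xi\|$. In that case $(\xi_n,\xi_n')\to(\xi,\xi')$ whenever $\xi_n'\rightharpoonup\xi'$.

\begin{lem}\label{lem:kazhdan}
The strong limits of sequences $\xi_n\in\cH_n$ span a dense subspace of $\cH$.
\end{lem}

\begin{proof}
For $e\in T\tS$, let $k_{n,e}\in\cH_n$ and $k_e\in\cH$ represent the functional $\xi\mapsto\xi(e)$. Kazhdan's theorem states that the Bergman metrics of the $Y_n$ converge to the Bergman metric of $\tS$ (see \cite{Rh}, \cite[Appendix]{McM} or \cite{BSW}). In our notation, $\|k_{n,e}\|\to\|k_e\|$. Any weak limit point $k'$ of $(k_{n,e})$ has $\|k'\|\leq\|k_e\|$ and
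\[
(k',k_e)=k'(e)=\lim\|k_{n,e}\|^2=\|k_e\|^2 .
\]
So $k'=k_e$, and $k_{n,e}\to k_e$ strongly. The forms $k_e$ span a dense subspace of $\cH$.
\end{proof}

We now construct the limit of the operators $B$. Fix a smooth function $\zeta\colon[0,\infty)\to[0,1]$ which vanishes near $0$ and equals $1$ on $[1,\infty)$. For $x\in\tS$ and $e\in T_x\tS$ define
\[
\Psi_e(\exp_xtv)=\zeta(t)\langle e,v\rangle\quad(v\in S_x\tS,\ t\geq0),\qquad b(e)=\frac1{2\pi}P\,d\Psi_e .
\]
We have $\int_1^\infty J(t,v)^{-1}dt\leq C$ by (A2), so $d\Psi_e\in L^2$. Its norm depends continuously on $e\in T\tS$ by dominated convergence in polar coordinates, and its pointwise values do too. Thus $e\mapsto d\Psi_e$ is continuous into $L^2$, and $b$ is a continuous one-form on $\tS$ with values in $\cH$.

\begin{lem}\label{lem:b}
Write $g=\varrho^2g_0$, where $g_0$ has curvature $-1$. If $e_1,e_2$ is an oriented orthonormal basis of $T_x\tS$, then
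\[
[b(e_1),b(e_2)]=\frac1{4\pi},\qquad b(e_1)(e_1)+b(e_2)(e_2)\leq\frac1{2\pi\varrho(x)} .
\]
\end{lem}

\begin{proof}
On geodesic circles around $x$ of radius at least one, $\Psi_{e_1}=\cos\theta$ and $\Psi_{e_2}=\sin\theta$. By \eqref{eq:cup} and Stokes' theorem,
\[
4\pi^2[b(e_1),b(e_2)]=\int_0^{2\pi}\cos\theta\,d\sin\theta=\pi .
\]
For the inequality, identify $(\tS,g_0)$ with the Poincar\'e disc $\mathbb D$, with coordinates $y_1,y_2$, so that $x=0$ and $\partial_{y_i}=2\varrho(x)e_i$ at the origin. The space $\cH$ is conformally invariant and contains $dy_i$. The mean value property gives $\xi_0(\partial_{y_i})=\pi^{-1}(\xi,dy_i)$ for $\xi\in\cH$. Hence
\[
b(e_1)(e_1)+b(e_2)(e_2)=\frac1{4\pi^2\varrho(x)}\int_{\mathbb D}\big(\partial_{y_1}\Psi_{e_1}+\partial_{y_2}\Psi_{e_2}\big)\,dy_1dy_2 .
\]
Since $\Psi_{e_1}^2+\Psi_{e_2}^2\leq1$, the divergence theorem on smaller concentric discs shows that the last integral is at most $2\pi$.
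\end{proof}

\begin{prop}\label{prop:limit}
If $\omega_n\in\cH_n$ and $\omega_n\rightharpoonup\omega$, then the lifts of $B\omega_n$ converge, as distributions on $\tS$, to the one-form $e\mapsto[\omega,b(e)]$.
\end{prop}

\begin{proof}
Let $\eta$ be a smooth compactly supported one-form on $\tS$, let $k$ be the dual vector field, and put $W=(2\pi)^{-1}\partial_\theta\hat\eta$. By \eqref{eq:defB} we must show that
\begin{equation}\label{eq:goal}
\int_{S\tS}f_{\omega_n}W\,d\mu\longrightarrow\int_{\tS}[\omega,b(k)]\,dA .
\end{equation}
It suffices to prove this along some subsequence of any given subsequence.

Choose $s_n\downarrow0$ so quickly that replacing $f_{\omega_n}$ by $f_n=f_{\omega_n,s_n}$ changes the left side by $o(1)$. Write $f_n=\pi^*\bar f_n+r_n$ as in Proposition~\ref{prop:uniform}. This decomposition does not depend on the exponent $a$, which we choose later. After passing to a subsequence, $d\bar f_n\rightharpoonup\xi$, where $\xi$ is a closed $L^2$ form. Since $d\bar f_n$ is orthogonal to $\cH_n$, Lemma~\ref{lem:kazhdan} gives $P\xi=0$.

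Fix $t\geq1$ and let $F_n$ be a primitive of $\omega_n$ on $\tS$. We have
\[
f_n=\int_0^te^{-s_n\tau}\hat\omega_n\circ\varphi_\tau\,d\tau+e^{-s_nt}f_n\circ\varphi_t,\qquad
\int_0^t\hat\omega_n\circ\varphi_\tau\,d\tau=F_n\circ\pi\circ\varphi_t-F_n\circ\pi .
\]
The function $W$ has integral zero on each fibre. Thus, with $W_t=W\circ\varphi_{-t}$,
\begin{equation}\label{eq:split}
\int f_nW\,d\mu=\int\big((F_n+\bar f_n)\circ\pi\circ\varphi_t\big)W\,d\mu+\int r_nW_t\,d\mu+o(1)
\end{equation}
as $n\to\infty$. We could drop the exponentials because, for fixed $t$, the integrals they multiply are bounded in $n$ by \eqref{eq:unif2}.

Let $D(x,t)$ be the geodesic disc of radius $t$ around $x$. By Stokes' theorem, the first term on the right of \eqref{eq:split} equals
\[
\frac1{2\pi}\int_{\tS}\bigg(\int_{D(x,t)}(\omega_n+d\bar f_n)\wedge d\Psi_{k(x)}\bigg)dA(x).
\]
Let $n\to\infty$ and then $t\to\infty$. The limit is $(2\pi)^{-1}\int[\omega+\xi,d\Psi_k]\,dA$. By \eqref{eq:cup} this is the right side of \eqref{eq:goal}. It remains to prove that
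\begin{equation}\label{eq:tail}
\lim_{t\to\infty}\ \limsup_{n\to\infty}\ \Big|\int r_nW_t\,d\mu\Big|=0 .
\end{equation}

Let $h_\tau$ be the flow of $U$. Then
\[
r_n=\int_0^1r_n\circ h_\tau\,d\tau-\int_0^1(1-\tau)(Ur_n)\circ h_\tau\,d\tau .
\]
A change of variables gives
\begin{equation}\label{eq:average}
\int r_nW_t\,d\mu=\int r_nW_t^0\,d\mu-\int(Ur_n)W^1_t\,d\mu,
\end{equation}
where $W^j_t=\int_0^1(1-\tau)^j(W_t\circ h_{-\tau})\Jac(h_{-\tau})\,d\tau$ for $j=0,1$.

By (A3) and the contraction of $E_s$, an orbit of $U$ meets $\supp W_t=\varphi_t(\supp W)$ in a set of length at most $Ce^{-\kappa t}$. So $\|W_t^j\|_{L^\infty}\leq Ce^{-\kappa t}$. As $\|W^j_t\|_{L^1}\leq\|W\|_{L^1}$, we get
\[
\|W^j_t\|_{L^2}\leq Ce^{-\kappa t/2}.
\]
By (A1), $h_\tau$ is $C^1$ and its Jacobian is $C^\beta$, uniformly for $|\tau|\leq1$. Hence the $C^\beta$ norm of $W^0_t$ grows at most exponentially in $t$. So does the volume of the unit neighbourhood of its support. It follows that $\|W^0_t\|_{H^{\beta/2}}\leq Ce^{\Lambda t}$ for some $\Lambda$. By interpolation, there is a small $a>0$, independent of $t$, for which $\|W^0_t\|_{H^a}\to0$ as $t\to\infty$.

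For fixed $t$ and large $n$, the supports of the $W_t^j$ embed in $SY_n$. Then \eqref{eq:unif2} bounds \eqref{eq:average} by $C(\|W^0_t\|_{H^a}+\|W^1_t\|_{L^2})$, with $C$ independent of $t$ and $n$. This proves \eqref{eq:tail}.
\end{proof}

\subsection{The trace formulas}

Let $S_n$ be the covariance operator of $Y_n$, and let $dA_0=\varrho^{-2}dA$ be the area form of $g_0$. Its total mass on $\Sigma$ is $A_0$.

\begin{thm}[Trace formulas]\label{thm:trace}
For every Anosov surface and every tower, both limits below exist, and
\[
\lim_{n\to\infty}\frac{\tr\big((*S_n)^2\big)}{d_n}=-\frac A{2\pi},\qquad
\lim_{n\to\infty}\frac{\tr S_n}{d_n}\leq\frac1{2\pi}\int_\Sigma\varrho\,dA_0 .
\]
\end{thm}

\begin{proof}
We first regularize the forms $B\omega$. Choose vector fields $Z_1,\dots,Z_N$ on $\Sigma$ which span every tangent space. For $z\in\R^N$ let $\Theta_z$ be the time-one map of $\sum z_iZ_i$, lifted to all coverings. Put
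\[
I_\varepsilon\xi=\int\Theta_z^*\xi\;j_\varepsilon(z)\,dz,
\]
where $j_\varepsilon$ is a smooth probability density supported in $\{|z|<\varepsilon\}$. The operator $I_\varepsilon$ commutes with $d$ and with deck transformations, and it acts as the identity on cohomology. For small $\varepsilon$ it has a smooth kernel supported near the diagonal, because $z\mapsto\Theta_z(x)$ is a submersion near $0$. We fix such an $\varepsilon$.

Let $(\omega_j)$ be an orthonormal basis of $\cH_n$ and let $\xi_j=I_\varepsilon B\omega_j$. By Lemma~\ref{lem:B}, $\xi_j$ is smooth, closed and cohomologous to $*S_n\omega_j$. For a tangent vector $e$ put $b_n(e)=\sum_j\xi_j(e)\,{*\omega_j}\in\cH_n$. This form is characterized by
\begin{equation}\label{eq:bn}
[\omega,b_n(e)]=(I_\varepsilon B\omega)(e)\qquad(\omega\in\cH_n).
\end{equation}
With $e_1,e_2$ an oriented orthonormal basis at the point of integration, we have
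\begin{align}
\int_{Y_n}[b_n(e_1),b_n(e_2)]\,dA&=\frac12\sum_{j,k}[\omega_j,\omega_k]\,[\xi_j,\xi_k]\notag\\
&=\frac12\sum_j(*S_n\omega_j,S_n{*\omega_j})=-\frac12\tr\big((*S_n)^2\big),\label{eq:tr2}\\
\int_{Y_n}\sum_{i=1}^2b_n(e_i)(e_i)\,dA&=\sum_j(\xi_j,*\omega_j)=\tr S_n .\label{eq:tr1}
\end{align}
Both integrands are invariant under $\Gamma/\Gamma_n$. So each integral is $d_n$ times an integral over a fixed fundamental domain of $\Gamma$ in $\tS$.

Since $\partial_\theta\hat\eta=\dv(\hat\eta\,\partial_\theta)$, the definition \eqref{eq:defB} and the estimate \eqref{eq:unif1} give $|(B\omega,\eta)|\leq C\|\omega\|_{L^2}\|\eta\|_{H^2}$, uniformly in $n$. By \eqref{eq:bn}, $\|b_n(e)\|_{L^2}\leq C_\varepsilon|e|$. Hence both integrands are bounded uniformly in $n$.

Let $b^\varepsilon=I_\varepsilon b$. Proposition~\ref{prop:limit} and \eqref{eq:bn} show that
\begin{equation}\label{eq:weak}
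[\omega_n',b_n(e)]\longrightarrow[\omega',b^\varepsilon(e)]\qquad\text{whenever }\omega_n'\in\cH_n,\ \omega'_n\rightharpoonup\omega' .
\end{equation}
Apply this first to strongly convergent sequences $\omega_n'$. By Lemma~\ref{lem:kazhdan}, the only weak limit point of $b_n(e)$ is $b^\varepsilon(e)$. Thus $b_n(e)\rightharpoonup b^\varepsilon(e)$, and in particular $b_n(e_i)(e_i)\to b^\varepsilon(e_i)(e_i)$. Now apply \eqref{eq:weak} with $\omega'_n=b_n(e_1)$. This gives $[b_n(e_1),b_n(e_2)]\to[b^\varepsilon(e_1),b^\varepsilon(e_2)]$.

By dominated convergence, \eqref{eq:tr2} and \eqref{eq:tr1} yield
\[
\frac{\tr\big((*S_n)^2\big)}{d_n}\to-2\int_\Sigma[b^\varepsilon(e_1),b^\varepsilon(e_2)]\,dA,\qquad
\frac{\tr S_n}{d_n}\to\int_\Sigma\sum_{i=1}^2b^\varepsilon(e_i)(e_i)\,dA .
\]
The left sides do not depend on $\varepsilon$. As $\varepsilon\to0$ we have $b^\varepsilon\to b$ locally uniformly, because $b$ is continuous. Lemma~\ref{lem:b} completes the proof.
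\end{proof}

\begin{coro}\label{cor:rigid}
If $(*S_n)^2$ is a scalar for infinitely many $n$, then $g$ has constant curvature.
\end{coro}

\begin{proof}
We restrict to these $n$. The operator $*S_n$ is conjugate to the invertible skew-symmetric operator $S_n^{1/2}{*}S_n^{1/2}$, so $(*S_n)^2=-c_n\Id$ with $c_n>0$. Since $2G_n/d_n\to A_0/2\pi$, the first trace formula gives $c_n\to A/A_0$.

Taking determinants, $\det S_n=c_n^{G_n}$. The inequality of arithmetic and geometric means then gives $\tr S_n\geq2G_n\sqrt{c_n}$. By the second trace formula,
\[
\int_\Sigma\varrho\,dA_0\geq\sqrt{AA_0}=\Big(\int_\Sigma\varrho^2\,dA_0\Big)^{1/2}\Big(\int_\Sigma dA_0\Big)^{1/2}.
\]
So equality holds in the Cauchy--Schwarz inequality, and $\varrho$ is constant.
\end{proof}

\section{Twisted Ruelle zeta functions on Anosov surfaces}\label{sec:zeta}

\subsection{Characters close to the trivial one}

Choose a disc around $s=0$ whose closure contains no non-zero eigenvalue of $\cL_X$ on any $\Omega^k_0$. By (R1), analytic perturbation theory applies to $L_\omega=\cL_X+\hat\omega$. For $\omega$ in a small ball in $\cH_\C(\Sigma)$, the spectral projector $\Pi_\omega$ for this disc is holomorphic in $\omega$. It has rank $1$ on functions and rank $2G$ on $\Omega^1_0$. In each degree (see \cite[Sections II.2.2 and VII.1.3]{Kato}),
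\begin{equation}\label{eq:kato}
\tr(L_\omega\Pi_\omega)=\tr(\Pi\hat\omega\Pi)+\tr(\Pi\hat\omega R_0\hat\omega\Pi)+O(|\omega|^3).
\end{equation}
Let $\lambda(\omega)$ be the eigenvalue in the disc on functions. Formulas \eqref{eq:kato} and \eqref{eq:defS} give
\begin{equation}\label{eq:lambda}
\lambda(\omega)=\frac{(S\omega,\omega)}A+O(|\omega|^3).
\end{equation}
Let $p_\omega(s)$ be the characteristic polynomial of $L_\omega$ on the range of $\Pi_\omega$ in $\Omega_0^1$.

\begin{lem}\label{lem:factor}
There is a holomorphic function $\nu$ such that
\[
p_\omega(s)=s^{2G-2}\big(s-\lambda(\omega)\big)\big(s-\nu(\omega)\big).
\]
\end{lem}

\begin{proof}
Put $\nu(\omega)=\tr(L_\omega\Pi_\omega|_{\Omega^1_0})-\lambda(\omega)$. By \eqref{eq:lambda}, the set where $\lambda(\omega)\neq0$ is dense. By continuity it suffices to show that, on this set, $p_\omega$ is divisible by $s^{2G-2}$ and vanishes at $\lambda=\lambda(\omega)$.

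Let $\eta$ be a smooth $d_\omega$-closed one-form on $\Sigma$. As $\lambda\neq0$, there is a unique $f\in\cD'_s$ with $L_\omega f=-\hat\eta$. The form $u=\eta+d_\omega f$ satisfies $\iota_Xu=0$ and $d_\omega u=0$, so $L_\omega u=0$. If $u=0$, then $f$ is smooth and constant on the fibres, so $\eta$ is $d_\omega$-exact on $\Sigma$. Hence the kernel of $L_\omega$ on $\Omega^1_0$ has dimension at least $\dim H^1(\Sigma,d_\omega)$. This is at least $2G-2$, because the twisted de Rham complex has Euler characteristic $2-2G$.

The second claim is the analogue of an observation in \cite[Proposition 2.2]{BL}. Let $0\neq f\in\cD'_s$ satisfy $L_\omega f=\lambda f$, and put $u=d_\omega f-\lambda f\alpha$. Then $\iota_Xu=0$ and $L_\omega u=\lambda u$. If $u$ were zero, applying $d_\omega$ to $d_\omega f=\lambda f\alpha$ would give $\lambda f\,d\alpha=0$, which is impossible. So $p_\omega(\lambda)=0$.
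\end{proof}

\begin{lem}\label{lem:second}
On $\Omega^1_0$ we have $\Pi\hat\omega\Pi=0$ and
\[
\tr(\Pi\hat\omega R_0\hat\omega\Pi)=\frac{(S\omega,\omega)}A-\frac{(S^{-1}{*\omega},*\omega)}{A_0}.
\]
\end{lem}

\begin{proof}
Let $\eta\in\cH_\C(\Sigma)$. Since $-\int_\Sigma K\,dA=A_0$, there is a smooth one-form $\sigma^0_\eta$ on $\Sigma$ such that
\[
\sigma_\eta=\frac{[\omega,\eta]}{A_0}\,\psi+\sigma^0_\eta\qquad\text{satisfies}\qquad d\sigma_\eta=\omega\wedge\eta .
\]
The function $\iota_X\sigma_\eta=\hat\sigma^0_\eta$ has mean zero, and $f_\eta\hat\omega$ has mean $c=(S\eta,\omega)/A$. So there is $h\in\cD'_s$ with $Xh=f_\eta\hat\omega-c-\iota_X\sigma_\eta$. Set
\[
w=\sigma_\eta-f_\eta\,\omega+dh+c\alpha\in\cD'_s .
\]
Then
\[
\iota_Xw=0,\qquad dw=\omega\wedge u_\eta+c\,d\alpha,\qquad \cL_Xw=\hat\omega u_\eta .
\]
As $\Pi\cL_X=0$, the last identity shows that $\Pi\hat\omega\Pi=0$. It also gives $R_0\hat\omega u_\eta=\Pi w-w$, and hence $\Pi\hat\omega R_0\hat\omega u_\eta=-\Pi\hat\omega w$.

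We pair this with $u^*_{\eta'}$. The three forms $\omega-\hat\omega\alpha$, $w$ and $u^*_{\eta'}$ are annihilated by $\iota_X$, so their wedge product is zero. Also $\omega\wedge u^*_{\eta'}=d(\sigma_{\eta'}-f^*_{\eta'}\omega)$. Therefore
\begin{align*}
-\pair{\hat\omega w}{u^*_{\eta'}}&=\int_Mw\wedge\omega\wedge u^*_{\eta'}=\int_Mdw\wedge(\sigma_{\eta'}-f^*_{\eta'}\omega)\\
&=\int_M\omega\wedge u_\eta\wedge\sigma_{\eta'}+c\int_M\big(\iota_X\sigma_{\eta'}-f^*_{\eta'}\hat\omega\big)\,d\mu .
\end{align*}
By \eqref{eq:fstar}, the second term is $2\pi c\,(S\eta',\omega)$. In the first term, the contribution of $df_\eta$ vanishes by Stokes' theorem, since $\omega\wedge d\sigma_{\eta'}=0$. What remains is
\[
\frac{[\omega,\eta']}{A_0}\int_M\omega\wedge\eta\wedge\psi=-\frac{2\pi}{A_0}[\omega,\eta]\,[\omega,\eta'],
\]
where the sign comes from the orientation of $M$.

Define $T$ on $\cH_\C(\Sigma)$ by $\Pi\hat\omega R_0\hat\omega u_\eta=u_{T\eta}$. By Lemma~\ref{lem:S} we have shown that
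\[
(ST\eta,\eta')=\frac{(S\omega,\eta)(S\omega,\eta')}A-\frac{(*\omega,\eta)(*\omega,\eta')}{A_0}.
\]
Thus $T\eta=A^{-1}(S\omega,\eta)\,\omega-A_0^{-1}(*\omega,\eta)\,S^{-1}{*\omega}$, and the formula for the trace follows.
\end{proof}

\begin{thm}\label{thm:local}
For small $\omega\in\cH_\C(\Sigma)$, the function
\[
R(s;\chi_\omega)\,\frac{s-\lambda(\omega)}{s^{2G-2}(s-\nu(\omega))}
\]
is holomorphic and has no zeros in the disc chosen above. The functions $\lambda$ and $\nu$ have the expansions \eqref{eq:taylor}.
\end{thm}

\begin{proof}
By (R2), the divisor of $R(s;\chi_\omega)$ in the disc is that of $p_\omega(s)/(s-\lambda(\omega))^2$. The first claim now follows from Lemma~\ref{lem:factor}. The expansions follow from \eqref{eq:kato}, \eqref{eq:lambda} and Lemma~\ref{lem:second}.
\end{proof}

\subsection{The order at zero}

\begin{prop}\label{prop:jump}
Suppose that $(*S)^2$ is not a scalar, and let $\mathcal E\subset\cH_\C(\Sigma)$ be a finite union of proper linear subspaces. Then there are arbitrarily small $\omega_+,\omega_-\notin\mathcal E$ with $m(\chi_{\omega_\pm})=2G-2\pm1$.
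\end{prop}

\begin{proof}
Let $q_1(\omega)=(S\omega,\omega)$ and $q_2(\omega)=(S^{-1}{*\omega},*\omega)$. These quadratic forms are non-degenerate. The identity $q_1=cq_2$ means $S=-c\,{*}S^{-1}{*}$, which is equivalent to $(*S)^2=-c\Id$. So $q_1$ and $q_2$ are not proportional.

As there are $2G\geq4$ variables, the cone $\{q_1=0\}$ is an irreducible hypersurface. It is contained neither in $\{q_2=0\}$ nor in a hyperplane. We can therefore choose $\omega_0\notin\mathcal E$ with $q_1(\omega_0)=0$ and $q_2(\omega_0)\neq0$. Choose also $\omega_1$ with $(S\omega_0,\omega_1)\neq0$.

As $\varepsilon\downarrow0$, the holomorphic functions $z\mapsto\varepsilon^{-2}\lambda(\varepsilon(\omega_0+z\omega_1))$ converge uniformly on $\{|z|\leq1\}$ to $q_1(\omega_0+z\omega_1)/A$. The limit has a simple zero at $z=0$. By Hurwitz's theorem there are $z_\varepsilon\to0$ such that $\omega_-=\varepsilon(\omega_0+z_\varepsilon\omega_1)$ satisfies $\lambda(\omega_-)=0$. For small $\varepsilon$ we have $\omega_-\notin\mathcal E$. We also have $\nu(\omega_-)\neq0$, because $\varepsilon^{-2}\nu(\omega_-)\to-q_2(\omega_0)/A_0$. Theorem~\ref{thm:local} gives $m(\chi_{\omega_-})=2G-3$.

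Exchanging the roles of $q_1$ and $q_2$ produces $\omega_+\notin\mathcal E$ with $\nu(\omega_+)=0$ and $\lambda(\omega_+)\neq0$. Then $m(\chi_{\omega_+})=2G-1$.
\end{proof}

\begin{thm}\label{thm:main}
Let $(\Sigma,g)$ be an Anosov surface whose curvature is not constant, and let $(\Gamma_n)$ be a tower. For all large $n$ there are arbitrarily small $\omega_\pm\in\cH_\C(Y_n)$ such that the representations $\chi_\pm=\Ind_{\Gamma_n}^\Gamma\chi_{\omega_\pm}$ are irreducible and
\[
m(\chi_\pm)=(2G-2)d_n\pm1 .
\]
\end{thm}

\begin{proof}
By Corollary~\ref{cor:rigid}, $(*S_n)^2$ is not a scalar for all large $n$. Fix such an $n$.

A non-trivial deck transformation of $Y_n$ has no fixed point. By the Lefschetz formula, its trace on $\cH_\C(Y_n)$ is $2<2G_n$, so its fixed vectors form a proper subspace. Let $\mathcal E$ be the union of these subspaces. Proposition~\ref{prop:jump}, applied to $Y_n$, gives arbitrarily small $\omega_\pm\notin\mathcal E$ such that the zeta function $R_{Y_n}(s;\chi_{\omega_\pm})$ of $Y_n$ has order
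\[
2G_n-2\pm1=(2G-2)d_n\pm1
\]
at the origin.

The map $\omega\mapsto\chi_\omega$ is injective near $0$. Hence the conjugates of $\chi_{\omega_\pm}$ under $\Gamma/\Gamma_n$ are pairwise distinct, and $\chi_\pm$ is irreducible by Mackey's criterion.

Finally, let $\gamma\in\Gamma$ be primitive. The cycles of $\gamma$ on $\Gamma/\Gamma_n$ correspond to the prime closed geodesics $\gamma'$ of $Y_n$ lying over $\gamma$. Decomposing $\chi_\pm(\gamma)$ along these cycles gives
\[
\det\big(\Id-\chi_\pm(\gamma)e^{-sl(\gamma)}\big)=\prod_{\gamma'}\big(1-\chi_{\omega_\pm}(\gamma')e^{-sl(\gamma')}\big).
\]
Hence $R(s;\chi_\pm)=R_{Y_n}(s;\chi_{\omega_\pm})$, which proves the theorem.
\end{proof}

The representation $\Ind_{\Gamma_n}^\Gamma\chi_\omega$ depends continuously on $\omega$, and at $\omega=0$ it is the regular representation of $\Gamma/\Gamma_n$. So Theorem~\ref{thm:A} follows.

\begin{coro}\label{cor:equiv}
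The conditions \textup{(i)--(v)} of Corollary~\ref{cor:B} are equivalent. If they fail, then $m(\chi)-(2G-2)\dim\chi$ takes every integer value.
\end{coro}

\begin{proof}
Rescaling the metric only rescales the variable $s$. So (i) implies (ii) and (v) by \cite[Corollaries B and C]{FS}. If (v) holds, then $2m(\chi)$ is $\dim\chi$ times the order of $\Phi$ at $0$. The trivial representation has $m=2G-2$ by (R2) and (R3), and (ii) follows. Clearly (ii) implies (iii) and (iv). Each of these implies (i) by Theorem~\ref{thm:main}.

For the last claim, note that $m(\chi)-(2G-2)\dim\chi$ is additive under direct sums. It equals $0$ for the trivial representation and $\pm1$ for $\chi_\pm$.
\end{proof}

\begin{rmrk}
The proof shows that every Anosov surface of non-constant curvature has a finite covering on which the formula of \cite{FS} already fails for one-dimensional representations, arbitrarily close to the trivial one. By \cite[Corollary 1.9]{CP}, none of these exceptional representations is unitary.
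\end{rmrk}

\end{document}
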